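\documentclass[12pt]{article}
\usepackage{times}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\oo}{\mathfrak{o}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\centerline{\large\bf Line bundles and Siegel modular forms in every characteristic}

\bigskip\bigskip
Throughout, rings are commutative with unit, $g\geq 2$ is an integer, $\kappa$ is a field and $p\geq 0$ is its characteristic. No value of $p$ is excluded. Weissauer [W] determined the Picard groups of the Siegel moduli stacks of genus $g\geq 3$ and odd level in sufficiently large characteristic, and derived from this unique factorization for modular forms. We determine these groups for every level and over every base on which the level is invertible. We also decide exactly when the ring of modular forms is factorial.

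\bigskip
{\it The moduli stacks}. For $N\geq 1$ put $\oo_N=\Z[\frac1N,\zeta_N]\subset\C$. For an $\oo_N$-scheme $S$ let $A_{g,S,N}$ be the stack over $S$ of principally polarized abelian schemes of dimension $g$ with a symplectic level $N$ structure. We omit $N$ if $N=1$. Let $\Gamma_g=Sp_{2g}(\Z)$, with principal congruence subgroups $\Gamma_g(N)$. For $\Gamma_g(N)\subseteq\Gamma\subseteq\Gamma_g$ let $A_{\Gamma,S}$ be the quotient stack of $A_{g,S,N}$ by $\Gamma/\Gamma_g(N)$. Its complex analytic version is the orbifold quotient of the Siegel upper half space $H_g$ by $\Gamma$. Let $E$ be the Hodge bundle and $\omega=\det E$. We use the following results from [CF], chapters III--V.
\begin{itemize}
\item $A_{\Gamma,S}$ is a smooth separated Deligne--Mumford stack of finite type over $S$ with geometrically irreducible fibres. Its cotangent bundle is $\Sym^2E$, the bundle of quadratic forms on the Lie algebra $E^*$.
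\item For $N\geq 3$ the stack $A_{g,\oo_N,N}$ is a scheme. It is the complement of a relative normal crossings divisor in a smooth projective toroidal compactification.
\item All regular functions on $A_{\Gamma,\kappa}$ are constant, $\omega$ has infinite order in $\Pic(A_{\Gamma,\kappa})$, and negative powers of $\omega$ have no nonzero sections.
\end{itemize}

{\it The theta bundle}. The fourth power of $\theta(\tau)=\sum_{n\in\Z^g}\exp(\pi i\,{}^tn\tau n)$ is a modular form of weight $2$ for $\Gamma_g(2)$, with integral Fourier coefficients and constant term $1$. Its divisor on $A_{g,\oo_2,2}$ therefore has no vertical component, and is four times a divisor $\Theta$. Put $\vartheta=\cO(\Theta)$, so that $\vartheta^{4}\cong\omega^{2}$. On $A_{g,S,N}$ we write
$$\xi=\omega\quad (N \text{ odd}),\qquad\qquad \xi=\vartheta\quad (N\text{ even}).$$

{\it The ring of modular forms}. For a ring $R$ let $M_{g,R}=\bigoplus_{k\geq 0}H^0(A_{g,R},\omega^k)$. All weights are included, odd as well as even.

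\bigskip
{\bf Unique Factorization Theorem}. {\it Let $R$ be an integral domain. For $g\geq 3$ the ring $M_{g,R}$ is factorial if and only if $R$ is factorial. The ring $M_{2,R}$ is factorial if and only if $R$ is factorial and has characteristic $2$.}

\bigskip
For $g\geq 3$ this rests on the case $N=1$ of our main result.

\bigskip
{\bf Theorem}. {\it Let $g\geq 3$ and $N\geq 1$, and let $S$ be any nonempty connected scheme over $\oo_N$. Then
$$\Pic(A_{g,S,N})\ \cong\ \Pic(S)\ \oplus\ \Z\cdot\xi\ \oplus\ C_N\ ,$$
where
$$C_N\cong\begin{cases}(\Z/N\Z)^{2g^2+g}& \text{for odd } N,\\ (\Z/N\Z)^{2g^2-g}\oplus(\Z/2N\Z)^{2g}&\text{for even } N.\end{cases}$$
In particular $\Pic(A_{g,\kappa})=\Z\cdot\omega$ for every field $\kappa$.}

\bigskip
Over algebraically closed fields we treat all congruence subgroups of $\Gamma_g$.

\bigskip
{\bf Proposition}. {\it Let $g\geq 3$ and $\Gamma_g(N)\subseteq\Gamma\subseteq\Gamma_g$, and let $\kappa$ be an algebraically closed field over $\oo_N$. Specialization gives a surjection
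$$H^2(\Gamma,\Z)\ \cong\ \Pic(A_{\Gamma,\overline\Q})\ \longrightarrow\ \Pic(A_{\Gamma,\kappa})\ ,$$
whose kernel is the $p$-primary torsion subgroup (zero if $p=0$). Hence $\Pic(A_{\Gamma,\kappa})\cong\Z\oplus\Hom(\Gamma,\kappa^*)$. Modulo torsion, $\omega$ is $d$ times a generator, where $d\in\{1,2\}$ does not depend on $\kappa$, and $d=1$ if $N$ is odd.}

\bigskip
{\it Remark}. In [W] the theorem is obtained for odd $N$ and for finite fields or $\overline\F_p$, under a condition $p>p_0$ with $p_0$ not computed. Factoriality for $g\geq 3$ is obtained there under the same condition. Over $\C$, factoriality is due to Freitag and Tsuyumine, see [F] and [Tsu]. The complex Picard groups were computed by Putman for $g\geq 4$ and $4\nmid N$ ([P], Theorems D and E), and the bound $d\leq 2$ goes back to Deligne [D]. Step 6 below derives the divisibility statements independently, by varying the characteristic. Picard groups over general bases were studied for $g=1$ by Fulton and Olsson [FO].

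{\it Remark}. In [W] factoriality is also asserted for $g=2$ and $p>p_0$. For the full ring of modular forms this fails in every odd characteristic, because of the forms of odd weight. The Picard groups for $g=2$, where the formula of the theorem does not hold, are not computed here.

{\it Remark}. We follow [W] in treating three questions separately: the primes different from $p$, the divisibility of $\omega$ by $p$, and the $p$-torsion, which is controlled by $1$-forms. The answers to the last two are obtained differently. For the divisibility we use the pencils of Moret-Bailly. For the torsion we prove a sharp vanishing theorem for tensors, stated in step 5.

\bigskip
{\it Fourier expansion}. Let $L=\Z^g$, with basis $e_1,\dots,e_g$. Mumford's family is the quotient of the torus $L\otimes\G_m$ by a symmetric matrix of periods $q_{jl}$, and its Lie algebra is $L\otimes\cO$. For an integral quadratic form $T=\sum_{j\leq l}t_{jl}x_jx_l$ on $L$ put $q^{T/N}=\prod_{j\leq l}q_{jl}^{t_{jl}/N}$. A section $\eta$ of $(\Sym^2E)^{\otimes i}$ on $A_{g,\kappa,N}$, with $\kappa$ algebraically closed, has an expansion
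$$\eta=\sum_T a(T)\,q^{T/N}\ ,\qquad a(T)\in(\Sym^2L^*)^{\otimes i}\otimes\kappa\ .$$
Thus $a(T)(v_1,\dots,v_i)$ is a quadratic form in each of the vectors $v_j\in L\otimes\kappa$. We need four standard properties (see [CF], chapters III, V and VII, and [L] for Koecher's principle with arbitrary weights).
\begin{itemize}
\item[(F1)] The expansion determines $\eta$, and $a(T)=0$ unless $T$ is positive semidefinite.
\item[(F2)] $\Gamma_g/\Gamma_g(N)$ acts on the sections. The Levi subgroup $GL(L)\subset\Gamma_g$ acts on expansions by change of basis, that is by $\sum a(T)q^{T/N}\mapsto\sum(a(T)\circ U)\,q^{(T\circ U)/N}$.
\item[(F3)] Restriction to products of $g$ elliptic curves corresponds to putting $q_{jl}^{1/N}=1$ for $j<l$.
\item[(F4)] Let $m$ be invertible in $\kappa$ and let $b=(b_{jl})$ be an integral symmetric matrix. Then $\sum_T\zeta_m^{\sum_{j\leq l} t_{jl}b_{jl}}\,a(T)\,q^{T/N}$ is the expansion of a section of level $Nm^2$.
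\end{itemize}
The section in (F4) is the prime-to-$p$ Hecke translate of $\eta$ by $\tau\mapsto\tau+Nb/m$. It has the stated expansion because the Mumford families with periods $q_{jl}$ and $\zeta_m^{Nb_{jl}}q_{jl}$ are both \'etale quotients of the family with periods $q_{jl}^m$, by isogenies which induce the identity on $L\otimes\cO$.

\bigskip
{\it Proof of the proposition and of the theorem}. Let $g\geq 3$. Steps 1--6 prove the proposition, and steps 7--9 deduce the theorem.

\medskip
1) {\it Input from the complex case}. We quote three results.
\begin{itemize}
\item[(i)] For $\Gamma$ of finite index in $\Gamma_g$ one has $H^1(\Gamma,\Q)=0$ and $H^2(\Gamma,\Q)\cong\Q$. This is Borel's stability theorem, in the range of degrees $\leq g-1$ given in [T], Theorem 2. Hence $\Hom(\Gamma,\C^*)$ is finite and $H^2(\Gamma,\Z)\cong\Z\oplus\Hom(\Gamma,\C^*)$.
\item[(ii)] The abelianization of $\Gamma_g(N)$ is isomorphic to the group $C_N$ of the theorem ([S], \S 2). Every prime dividing its order divides $N$.
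\item[(iii)] $\Gamma_g(N)$ is generated by the $\Gamma_g$-conjugates of $u_1^N$, where $u_j$ denotes the transvection $\tau_{jj}\mapsto\tau_{jj}+1$ (Mennicke [M]).
\end{itemize}

2) {\it Specialization}. Put $X=A_{\Gamma,\oo_N}$. Let $F$ be a number field containing $\zeta_N$, and let $\oo_F$ be the integral closure of $\oo_N$ in $F$. The stack $X_{\oo_F}$ is regular with integral fibres, and the units on $X_F$ are constant. So there is an exact sequence
\begin{equation}
0\to\Pic(\oo_F)\to\Pic(X_{\oo_F})\to\Pic(X_F)\to 0\ .
\end{equation}
Let $\Lambda\subset\overline\Q$ be the union of the $\oo_F$. Since $\Pic(\Lambda)=0$, in the limit we get
$$P:=\Pic(X_{\overline\Q})=\Pic(X_\Lambda)\ .$$
For algebraically closed $\kappa$ we extend $\oo_N\to\kappa$ to $\Lambda$. This defines the specialization map $sp:P\to\Pic(X_\kappa)$.

Choose a multiple $N'\geq 3$ of $N$ which is invertible in $\kappa$. Over $\Lambda[\frac1{N'}]$ let $X'$ be the moduli scheme of level $N'$, and let $\overline X'$ be a smooth projective toroidal compactification. Then $X'\to X$ is a torsor under $G=\Gamma/\Gamma_g(N')$. Let $\ell\neq p$ be a prime. As the boundary has relative normal crossings, the direct images of $\mu_{\ell^n}$ from $X'$ to the base are locally constant and commute with base change away from $\ell$. By the Hochschild--Serre spectral sequence the same comparison holds for $X$. Thus
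\begin{equation}
H^j(X_\kappa,\mu_{\ell^n})\ \cong\ H^j(X_\C,\mu_{\ell^n})\ \cong\ H^j(\Gamma,\mu_{\ell^n})\ ,
\end{equation}
compatibly with the Chern classes of the elements of $P$.

\medskip
3) {\it The primes different from $p$}. By (2) for $X'$ and by (i), the groups $H^1(\overline X'_\kappa,\mu_{\ell^n})\subseteq H^1(X'_\kappa,\mu_{\ell^n})$ have order bounded independently of $n$. So the Picard variety of $\overline X'_\kappa$ is trivial. By the theorem of the base, $\Pic(\overline X'_\kappa)$ is finitely generated, and so is its quotient $\Pic(X'_\kappa)$. The kernel of $\Pic(X_\kappa)\to\Pic(X'_\kappa)$ is the finite group $\Hom(G,\kappa^*)$. Hence $\Pic(X_\kappa)$ is finitely generated.

The Kummer sequence now gives an injection
$$\Pic(X_\kappa)\otimes\Z_\ell\ \hookrightarrow\ H^2(X_\kappa,\Z_\ell(1))\ \cong\ H^2(\Gamma,\Z)\otimes\Z_\ell\ .$$
Its cokernel is the Tate module of $H^2(X_\kappa,\G_m)$, so it is torsion free. The target has rank one by (i), and $\omega$ has infinite order. So the injection is bijective. For $\kappa=\overline\Q$ this holds for all $\ell$, whence $c_1:P\cong H^2(\Gamma,\Z)$. For general $\kappa$ we conclude that $sp\otimes\Z_\ell$ is bijective for every $\ell\neq p$. In particular $sp$ is bijective if $p=0$.

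\medskip
4) {\it Divisibility by $p$}. Let $p>0$, and let $E_0$ be a supersingular elliptic curve. Let $H\subset\alpha_p^2\times\PP^1\subset E_0^2\times\PP^1$ be the tautological subgroup of order $p$, whose Lie algebra is $\cO(-1)$. The abelian scheme $\mathcal B=(E_0^2\times\PP^1)/H$ over $\PP^1$ admits a principal polarization. This is the pencil of Moret-Bailly, and it exists for every $p$, including $p=2$ ([MB], see also [KO]).

The group $H$ is the kernel of Frobenius on the vector group $\cO(-1)$, so its co-Lie complex is $[\cO(p)\to\cO(1)]$. The same complex is computed by the map from the Hodge bundle of $\mathcal B$ to the trivial Hodge bundle of $E_0^2\times\PP^1$. Hence the Hodge bundle of $\mathcal B$ has degree $p-1$.

The product of $\mathcal B$ with a fixed principally polarized abelian variety of dimension $g-2$ defines a morphism $\PP^1_\kappa\to A_{g,\kappa}$. As $\PP^1_\kappa$ is simply connected, it lifts to the finite \'etale cover $X_\kappa$. We obtain a homomorphism
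\begin{equation}
\deg:\Pic(X_\kappa)\to\Z\qquad\text{with}\qquad\deg(\omega)=p-1\ .
\end{equation}

5) {\it Torsion of order $p$}. Since $X_\kappa$ is smooth, the sequence of \'etale sheaves
$$0\to\cO^*\xrightarrow{\ p\ }\cO^*\xrightarrow{\ d\log\ }\Omega^1$$
is exact. The group $H^0(X_\kappa,\cO^*)=\kappa^*$ is $p$-divisible, so $\Pic(X_\kappa)[p]$ embeds into $H^0(X_\kappa,\Omega^1)$. For $g\geq 3$ this space is zero, by the case $i=1$ of the following result, which is proved below.

\bigskip
{\bf Vanishing Theorem}. {\it Let $g\geq 2$ and $\Gamma_g(N)\subseteq\Gamma\subseteq\Gamma_g$, and let $\kappa$ be a field over $\oo_N$ of characteristic $p>0$. Then for $0<i<g$
$$H^0\bigl(A_{\Gamma,\kappa},(\Omega^1)^{\otimes i}\bigr)=0\qquad\text{and}\qquad H^0\bigl(A_{\Gamma,\kappa},\Omega^i\bigr)=0\ ,$$
except when $p=2$ and $i=g-1$. In the exceptional case both spaces have dimension one.}

\bigskip
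{\it Remark}. The case $i=1$, $p\neq 2$ is the vanishing theorem of [W]. An extension to alternating forms of degree $i<\min(\frac g2,\frac{p-1}2)$ is announced there. Over $\C$, holomorphic differential forms of degree $0<i<g$ are known to vanish by work of Freitag and Weissauer, see [W2]. For $g=p=2$ the exceptional section is the form of weight $(2,0)$ found by Cl\'ery and van der Geer [CG].

{\it Remark}. For tensors the bound $i<g$ is optimal in every characteristic. The expression $(v_1\wedge\dots\wedge v_g)^{\otimes 2}$ is quadratic in each $v_j$, so it embeds $\omega^2$ into $(\Omega^1)^{\otimes g}$. Nonzero forms of weight two are given by $\theta^4$ for odd $p$, and by the square of the Hasse invariant for $p=2$.

\medskip
6) {\it The generator}. Let $p>0$. By steps 3--5 the group $\Pic(X_\kappa)$ is finitely generated of rank one, it has no $p$-torsion, and $\deg(\omega)$ is prime to $p$. So $\Pic(X_\kappa)/\Z\omega$ is finite of order prime to $p$. The cokernel of $sp$ is a quotient of this group, and by step 3 it is a $p$-group. Hence $sp$ is surjective. Its kernel is a finite $p$-group by step 3, and contains the $p$-primary torsion by step 5.

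Write $\omega$ as $d$ times a generator of $P$ modulo torsion, with $d>0$. By what we just proved, the same $d$ occurs for every $\kappa$. So (3) shows
$$d\ \mid\ p-1\qquad\text{for every prime } p\nmid N\ .$$
For odd $N$ take $p=2$ to get $d=1$. In general, Dirichlet's theorem provides a prime $p\nmid N$ with $p\equiv-1$ mod $d$, and so $d\mid 2$. This proves the proposition.

From now on let $\Gamma=\Gamma_g(N)$. For even $N$ the relation $\vartheta^4\cong\omega^2$ forces $d=2$, and shows that $\vartheta$ generates $P$ modulo torsion. By (i) and (ii) we get, for all $N$,
$$P=\Z\cdot\xi\oplus P_{tors}\ ,\qquad P_{tors}\cong C_N\ .$$
Since $C_N$ has no $p$-torsion, $sp$ is bijective for every algebraically closed field $\kappa$ over $\oo_N$.

\medskip
7) {\it Descent to $\oo_N$}. Put $K=\Q(\zeta_N)$. We first show that $\Gal(\overline\Q/K)$ acts trivially on $P$. It fixes $\xi$, so it remains to consider
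$$P[n]=H^1(X_{\overline\Q},\mu_n)=\Hom(\Gamma_g(N),\mu_n)\ .$$
The product of the Tate curves with parameters $t_1^N,\dots,t_g^N$ has a level $N$ structure over $\oo_N[[t_1,\dots,t_g]][1/t_1\cdots t_g]$. This gives a point $s$ of $X$ with values in that ring, and translates $\gamma s$ for $\gamma\in\Gamma_g$. The ring $B=\overline\Q[[t_1,\dots,t_g]][1/t_1\cdots t_g]$ is factorial, so $H^1(B,\mu_n)=B^*/B^{*n}=(\Z/n\Z)^g$, with basis the classes of the $t_j$. The Galois group acts on $B$ through the coefficients, and fixes this basis. The pullback maps
$$(\gamma s)^*:\ P[n]\to(\Z/n\Z)^g$$
are Galois equivariant, because $\gamma s$ is defined over $K$. By comparison with a product of punctured discs, $(\gamma s)^*$ records the values of a character on the local monodromies $\gamma u_j^N\gamma^{-1}$. By (iii) these maps are jointly injective. So the Galois action is trivial.

The Hochschild--Serre spectral sequence therefore gives an exact sequence
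$$0\to\Pic(X_K)\to P\to\Br(K)\to H^2(X_K,\G_m)\ .$$
Putting $t_1=\dots=t_g=t$ in $s$ yields a point $s_0$ of $X$ with values in $\oo_N((t))$. Since $\Br(K)\to\Br(K((t)))$ is injective, so is the last map, and $\Pic(X_K)=P$. The ring $\oo_N[[t]]$ is regular and $t$ is a prime element, so $\Pic(\oo_N((t)))=\Pic(\oo_N)$. Hence $s_0^*$ splits the sequence (1) for $F=K$. Lifting $P_{tors}$ by this splitting, we obtain a subgroup
$$P_0=\Z\cdot\xi\oplus C_N\ \subseteq\ \Pic(X)$$
which maps isomorphically onto $\Pic(X_\kappa)$ for every algebraically closed field $\kappa$ over $\oo_N$.

\medskip
8) {\it Cohomology of the structure sheaf}. We claim that for every $\oo_N$-module $J$
\begin{equation}
H^0(X,\cO_X\otimes J)=J\ ,\qquad H^1(X,\cO_X\otimes J)=0\ .
\end{equation}
First let $J=\kappa$ be an algebraically closed field. Only $H^1$ is in question. Lan's higher Koecher principle [L] holds in all characteristics prime to the level. It says that restriction from $\overline X'_\kappa$ to $X'_\kappa$ is bijective on the cohomology of canonically extended automorphic bundles in degrees $<c-1$, where $c$ is the codimension of the boundary of the minimal compactification. Here $c=g\geq 3$, so $H^1(X'_\kappa,\cO)=H^1(\overline X'_\kappa,\cO)$.

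For $p=0$ this group vanishes by Hodge theory, since $\overline X'_\C$ has first Betti number zero. For $p>0$, the kernel of Frobenius on $H^1(\overline X'_\kappa,\cO)$ is the space of locally exact global $1$-forms, which is zero by the vanishing theorem. So Frobenius is bijective on this finite dimensional space. The space is then spanned by the fixed vectors of Frobenius, which form the group $H^1_{et}(\overline X'_\kappa,\Z/p\Z)$. Specialization of fundamental groups is surjective for the smooth proper scheme $\overline X'$. So the last group embeds into $\Hom(\Gamma_g(N'),\Z/p\Z)$, which is zero by (ii).

Thus $H^1(X'_\kappa,\cO)=0$ in both cases, and $H^1(X_\kappa,\cO)=H^1(G,\kappa)=\Hom(G,\kappa)$. This is zero by (ii), because $G$ is a quotient of $\Gamma_g(N)$.

By flat base change (4) holds for $J=K$ and for the residue fields of $\oo_N$. Since $X$ is flat over $\oo_N$ and cohomology commutes with filtered colimits, it follows for all torsion modules. The sequence $0\to\oo_N\to K\to K/\oo_N\to0$ then gives it for $J=\oo_N$. A finitely generated module is the direct sum of a projective module and a torsion module, so (4) follows in general.

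\medskip
9) {\it Arbitrary bases}. Let $S$ be any $\oo_N$-scheme, $f:X_S\to S$ the projection, and $\cL$ a line bundle on $X_S$. For $x\in S$ let $c(x)\in P_0$ be the class of $\cL$ on a geometric fibre over $x$. We prove:
\begin{itemize}
\item[$(*)$] Every point of $S$ has a neighbourhood $U$ such that $\cL$ is isomorphic on $X_U$ to the pullback of an element of $P_0$.
\end{itemize}
This implies that $c$ is locally constant. By (4) we have $f_*\cO=\cO_S$. So if $c=0$, then $(*)$ also implies that $f_*\cL$ is invertible and $\cL=f^*f_*\cL$. For connected nonempty $S$ we get an exact sequence $0\to\Pic(S)\to\Pic(X_S)\to P_0\to0$, split by pullback. So $(*)$ implies the theorem.

Since $X$ is of finite presentation, we may assume that $S=\Spec R$ with $R$ of finite type over $\oo_N$. We use induction on $\dim R$ and treat three cases in turn.

Suppose that $R$ is normal; we may take it to be a domain. After a twist by an element of $P_0$, the bundle $\cL$ is trivial on the geometric generic fibre. Its sections on the generic fibre then form a line, so it is trivial on that fibre too. A trivialization there is a rational section on $X_S$ with vertical divisor. As $f$ is smooth with geometrically irreducible fibres, this divisor is $f^*D$ for a Weil divisor $D$ on $S$. Hence $\cL\cong f^*\cO_S(D)$. By faithful flatness $\cO_S(D)$ is invertible, and $(*)$ follows.

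Suppose that $R$ is reduced. Let $R'$ be its normalization, which is finite over $R$, and let $I$ be the conductor. Then $R=R'\times_{R'/I}R/I$ and $\dim R/I<\dim R$, so $(*)$ holds over $R'$ and over $R/I$. The function $c$ is locally constant on $\Spec R'$, and hence on $S$. So we may assume $c=0$. It suffices to trivialize $\cL$ after localizing $R$ at a prime ideal. Then $R'$ and $R/I$ are semilocal, so $\cL$ has nowhere vanishing sections over both. Over $R'/I$ these differ by a unit, which lies in $(R'/I)^*$ by (4). This unit lifts to the semilocal ring $R'$, so after rescaling the two sections agree. By flatness of $X$ they glue to a nowhere vanishing section over $R$.

For arbitrary $R$, we may assume by the previous case that $\cL$ is trivial over $R_{red}$. A trivialization lifts along every extension of rings with square-zero kernel $J$, because $H^1(X,\cO_X\otimes J)=0$. So $\cL$ is trivial over $R$. This proves $(*)$ and the theorem. \hfill$\square$

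\bigskip
{\it Proof of the vanishing theorem}. We may assume that $\kappa$ is algebraically closed. We regard $\Omega^i$ as the bundle of alternating tensors in $(\Omega^1)^{\otimes i}=(\Sym^2E)^{\otimes i}$. In a)--d) we bound the dimension of the space of all tensors. For this we may pass to a finite \'etale cover, and so assume that $\Gamma=\Gamma_g(N)$ with $N\geq 3$. Let $\eta=\sum a(T)q^{T/N}$ be a section, with $0<i<g$.

The idea of restricting mod $p$ forms to torsion points, used in a) and b), also underlies the Sturm bounds of Richter and Westerholt-Raum [RW].

\medskip
a) {\it Products of elliptic curves}. Let $L'=\Z e_1+\dots+\Z e_{g-1}$, and let $a(T)'$ denote the restriction of $a(T)$ to $(L'\otimes\kappa)^i$. We claim that for all integers $n_1,\dots,n_g$ with $n_g>0$
\begin{equation}
\sum_{T:\ T(e_j)=n_j\text{ for all }j}a(T)'\ =\ 0\ .
\end{equation}
The sum is finite by (F1).

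Let $Y$ be the connected affine modular curve of level $N$ over $\kappa$. Pull back $\eta$, as a section of $(\Sym^2E)^{\otimes i}$, along the product map $Y^g\to A_{g,\kappa,N}$. There $E=\omega_1\oplus\dots\oplus\omega_g$, where $\omega_j$ comes from the $j$-th factor. Project the pullback to $(\Sym^2(\omega_1\oplus\dots\oplus\omega_{g-1}))^{\otimes i}$. By (F3), the left side of (5) is the coefficient of $\prod_jq_{jj}^{n_j/N}$ in the expansion of this projection.

The bundle onto which we projected comes from $Y^{g-1}$. So the projection can be written as $\sum_\alpha F_\alpha\otimes h_\alpha$, with linearly independent sections $F_\alpha$ on $Y^{g-1}$ and regular functions $h_\alpha$ on the last factor. Let $\gamma\in SL_2(\Z)\subset\Gamma_g$ act on the last factor. By (F1), the expansion of the translate of $\eta$ by $\gamma$ contains no negative power of $q_{gg}$. The expansions of the $F_\alpha$ are linearly independent, so no $h_\alpha$ has a pole at the cusp $\gamma\infty$. This holds for all cusps, so the $h_\alpha$ are constant. Hence the expansion of the projection does not involve $q_{gg}$, which is (5).

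\medskip
b) {\it Separation of the coefficients}. Apply (5) to the twisted sections of (F4). For all $m$ prime to $p$ and all $b$ we obtain
$$\sum_{T:\ T(e_j)=n_j\text{ for all }j}\zeta_m^{\sum_{j\leq l}t_{jl}b_{jl}}\ a(T)'\ =\ 0\ .$$
Choose $m$ so large that the finitely many semidefinite $T$ in this sum are distinct modulo $m$. They then define distinct characters of the group of matrices $b$. By the linear independence of characters each term vanishes:
\begin{equation}
T(e_g)\neq0\quad\Longrightarrow\quad a(T)'=0\ .
\end{equation}
By (F2) this holds with respect to every basis of $L$.

\medskip
c) {\it The nonconstant terms}. Let $T\neq 0$ and $v_1,\dots,v_i\in L$. Since $i<g$, these vectors lie in a direct summand $L'\subset L$ of rank $g-1$. Let $e$ generate a complement of $L'$. A nonzero semidefinite form cannot vanish on all of $e+L'$, because this set spans $L$. So $L$ has a basis in which $e_1,\dots,e_{g-1}$ span $L'$ and $T(e_g)\neq0$. By (6) we get $a(T)(v_1,\dots,v_i)=0$.

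A quadratic form on $L\otimes\kappa$ is determined by its values on the vectors $e_j$ and $e_j+e_l$, also for $p=2$. Applying this to each variable gives $a(T)=0$. So $\eta$ is determined by its constant term $a=a(0)$.

\medskip
d) {\it The constant term}. The matrices $U\in SL_g(\Z)$ with $U\equiv1$ mod $N$ fix $\eta$, and they map onto $SL_g(\F_p)$. So $a$ is invariant under $SL_g(\F_p)$. Fix $v_2,\dots,v_i\in\F_p^g$. Their span $W$ has codimension $r\geq g-i+1\geq2$. Put $Q(v)=a(v,v_2,\dots,v_i)$. The pointwise stabilizer of $W$ in $SL_g(\F_p)$ is transitive on $\F_p^g\setminus W$, so $Q$ has a constant value $c\in\kappa$ on this set. Let $w\in W$, and let $u,u'\in\F_p^g$ be linearly independent modulo $W$.

For odd $p$ use the identity $Q(x+y)+Q(x-y)=2Q(x)+2Q(y)$. The pair $(u,w)$ gives $Q(w)=0$. The pair $(u,u')$ gives $2c=4c$, so $c=0$. Hence $a=0$.

For $p=2$ use the identity
$$Q(x+y+z)+Q(x+y)+Q(x+z)+Q(y+z)+Q(x)+Q(y)+Q(z)=0\ .$$
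The triple $(u,u',w)$ gives $Q(w)=0$. If $r\geq3$, a triple which is linearly independent modulo $W$ gives $7c=0$, so $c=0$. Now $r=2$ occurs only if $i=g-1$ and $v_2,\dots,v_i$ are linearly independent. So $a=0$ for $i<g-1$. For $i=g-1$, the function $a$ vanishes on dependent tuples in $\F_2^g$. It is constant on independent tuples, as $SL_g(\F_2)$ permutes these transitively. So in this case the space of sections has dimension at most one.

\medskip
e) {\it The exceptional form}. Let $p=2$ and $i=g-1$, and let $\Gamma$ be arbitrary again. It remains to construct a nonzero alternating section. For $v_1,\dots,v_{g-1}\in\F_2^g$ put $\beta(v_1,\dots,v_{g-1})=1$ if these vectors are linearly independent, and $\beta(v_1,\dots,v_{g-1})=0$ otherwise. As a function of any one vector, $\beta$ is either zero or the quadratic form $x^2+xy+y^2$ on a two-dimensional quotient of $\F_2^g$. So $\beta$ is a nonzero $GL_g(\F_2)$-invariant element of $(\Sym^2(\F_2^g)^*)^{\otimes(g-1)}$. It is alternating. Indeed it is symmetric, it vanishes when two vectors coincide, and evaluations at vectors span the dual of the space of quadratic forms.

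Verschiebung induces a linear map $V^*:E\to E^{(2)}$, which is an isomorphism over the dense ordinary locus. On that locus the solutions $\sigma\in E$ of $\sigma^{(2)}=V^*\sigma$ form an \'etale local system of $\F_2$-vector spaces, and any basis $\sigma_1,\dots,\sigma_g$ of it is a basis of $E$ ([K], 4.1). Substitute $\sigma_1,\dots,\sigma_g$ for the coordinate functions in $\beta$. By invariance the result does not depend on the basis. It is a nowhere vanishing section $\eta_\beta$ of $\Omega^{g-1}$ on the ordinary locus. (Such constructions from invariants of $GL_g(\F_p)$ are familiar in the theory of $G$-zips, see [IK].)

On a connected affine \'etale chart $\Spec R$ of $A_{\Gamma,\kappa}$ on which $E$ is trivial, the coordinates $y_j$ of a solution satisfy equations $y_j^2=\sum_lh_{jl}y_l$ with $h_{jl}\in R$. The $R$-algebra they generate is spanned by the square-free monomials, so they are integral over $R$. The coordinates of $\eta_\beta$ are polynomials in the coordinates of solutions, and they lie in the fraction field of the normal domain $R$. So they lie in $R$, and $\eta_\beta$ is regular everywhere. \hfill$\square$

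\bigskip
{\it Proof of the unique factorization theorem}. We use Nagata's criterion. Let $D$ be a domain satisfying the ascending chain condition for principal ideals, and let $\Sigma\subset D$ be a multiplicative set generated by prime elements. If $\Sigma^{-1}D$ is factorial, then so is $D$.

\medskip
1) {\it Reduction to fields}. Let $\kappa$ be the fraction field of $R$. The ring $M_{g,\kappa}$ is a graded domain, because $A_{g,\kappa}$ is integral. By flatness, $M_{g,R}$ is a subring of it and $M_{g,R}\otimes_R\kappa=M_{g,\kappa}$. A form of weight zero equals its constant Fourier coefficient, so the weight zero part of $M_{g,R}$ is $R$. If $M_{g,R}$ is factorial, then so is its localization $M_{g,\kappa}$. So is $R$, since all factors of a nonzero element of weight zero have weight zero.

Conversely, let $R$ be factorial. In an ascending chain of nonzero principal ideals of $M_{g,R}$, the highest weights of the generators eventually become constant. From then on the quotients of consecutive generators lie in $R$, and the chain stops because a nonzero Fourier coefficient has only finitely many prime factors. A prime element $\pi$ of $R$ remains prime in $M_{g,R}$, since by flatness $M_{g,R}/\pi M_{g,R}$ embeds into the domain $M_{g,R/\pi R}$. By Nagata's criterion, $M_{g,R}$ is factorial if $M_{g,\kappa}$ is. So we may assume $R=\kappa$.

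\medskip
2) {\it Genus at least three}. By the theorem, $\Pic(A_{g,\kappa})=\Z\cdot\omega$. So every prime divisor $Z$ of the smooth stack $A_{g,\kappa}$ is the divisor of a modular form $f_Z$. A homogeneous form is divisible by $f_Z$ if and only if it vanishes along $Z$. Hence $f_Z$ is a prime element. Every nonzero homogeneous form is a constant times a product of such elements. Inverting all $f_Z$ thus inverts all nonzero homogeneous elements, and yields a Laurent polynomial ring in one variable over a field. By Nagata's criterion $M_{g,\kappa}$ is factorial.

\medskip
3) {\it Genus two, $p\neq2$}. Igusa's cusp forms $\chi_{10}$ and $\chi_{35}$, of weights $10$ and $35$, can be normalized to have coprime integral Fourier coefficients [I]. So they are nonzero in $M_{2,\kappa}$. One has $\chi_{10}=(q_{12}-2+q_{12}^{-1})q_{11}q_{22}+\cdots$, so $\chi_{10}$ has order exactly one in $q_{11}$. Over $\C$ it vanishes only at products of two elliptic curves. The same holds over $\kappa$, because the divisor of $\chi_{10}$ is flat over $\Z$ and specializations of products are products.

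Assume that $M_{2,\kappa}$ is factorial. The prime factors of $\chi_{35}$ are homogeneous, and one of them, say $h$, has odd weight. The automorphism $(1,-1)$ of a product of elliptic curves acts on $\omega$ by $-1\neq 1$, so $h$ vanishes at all products. Hence $\chi_{10}$ divides a power of $h$, and therefore $\chi_{10}=c\,h^n$ with $c\in\kappa^*$. Comparing orders in $q_{11}$ gives $n=1$. This is impossible, since $h$ has odd weight.

\medskip
4) {\it Genus two, $p=2$}. By [CG], Theorem 1.1, and extension of scalars from $\F_2$,
$$M_{2,\kappa}=\kappa[\psi_1,\chi_{10},\psi_{12},\chi_{13},\chi_{48}]\big/\bigl(\chi_{13}^4+\psi_1^3\chi_{10}\chi_{13}^3+\psi_1^4\chi_{48}+\chi_{10}^4\psi_{12}\bigr)\ .$$
Modulo $\psi_1$ the relation becomes $\chi_{13}^4+\chi_{10}^4\psi_{12}$. This polynomial is linear in $\psi_{12}$ with coprime coefficients, hence irreducible. So $\psi_1$ is a prime element. After inverting $\psi_1$ one can eliminate $\chi_{48}$, which leaves the factorial ring $\kappa[\psi_1^{\pm1},\chi_{10},\psi_{12},\chi_{13}]$. By Nagata's criterion $M_{2,\kappa}$ is factorial. \hfill$\square$

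\newpage
\centerline{\bf References}

\bigskip
[CF] Chai C.-L., Faltings G., Degeneration of Abelian Varieties, Ergebnisse der Mathematik und ihrer Grenzgebiete 22, Springer (1990)

[CG] Cl\'ery F., van der Geer G., Modular forms of degree two and curves of genus two in characteristic two, Int. Math. Res. Not. (2022), arXiv:2003.00249

[D] Deligne P., Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques, C. R. Acad. Sci. Paris 287 (1978), A203--A208

[F] Freitag E., Die Irreduzibilit\"at der Schottkyrelation, Arch. Math. 40 (1983), 255--259

[FO] Fulton W., Olsson M., The Picard group of $\mathcal M_{1,1}$, Algebra Number Theory 4 (2010), 87--104

[I] Igusa J.-I., On the ring of modular forms of degree two over $\Z$, Amer. J. Math. 101 (1979), 149--183

[IK] Imai N., Koskivirta J.-S., Automorphic vector bundles on the stack of $G$-zips, Forum Math. Sigma 9 (2021)

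[K] Katz N.M., $p$-adic properties of modular schemes and modular forms, in Modular Functions of One Variable III, Lecture Notes in Math. 350, Springer (1973)

[KO] Katsura T., Oort F., Families of supersingular abelian surfaces, Compositio Math. 62 (1987), 107--167

[L] Lan K.-W., Higher Koecher's principle, Math. Res. Lett. 23 (2016), 163--199

[M] Mennicke J., Zur Theorie der Siegelschen Modulgruppe, Math. Ann. 159 (1965), 115--129

[MB] Moret-Bailly L., Familles de courbes et de vari\'et\'es ab\'eliennes sur $\PP^1$, I and II, Ast\'erisque 86 (1981), 109--140

[P] Putman A., The Picard group of the moduli space of curves with level structures, Duke Math. J. 161 (2012), 623--674

[RW] Richter O.K., Westerholt-Raum M., Sturm bounds for Siegel modular forms, Res. Number Theory 1 (2015), arXiv:1501.07733

[S] Sato M., The abelianization of the level 2 mapping class group, arXiv:0804.4789; published as The abelianization of the level $d$ mapping class group, J. Topol. 3 (2010), 847--882

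[T] Tshishiku B., Borel's stable range for the cohomology of arithmetic groups, J. Lie Theory 29 (2019), arXiv:1904.04902

[Tsu] Tsuyumine S., Factorial property of a ring of automorphic forms, Trans. Amer. Math. Soc. 296 (1986), 111--123

[W] Weissauer R., Siegel modular forms mod $p$, arXiv:0804.3134 (2008)

[W2] Weissauer R., Vektorwertige Siegelsche Modulformen kleinen Gewichtes, J. Reine Angew. Math. 343 (1983), 184--202

\end{document}
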